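\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{known}{Previous bounds}
\newtheorem*{atst}{Jones' theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\C{\mathcal{C}}
\def\e{\epsilon}
\def\g{\gamma}
\def\s{\sigma}
\def\w{\omega}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tsp}{tsp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\cred}{cr}
\DeclareMathOperator{\card}{card}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

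\title[The planar universal Traveling Salesman problem]{The exponent of the planar universal Traveling Salesman problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A linear order on the $N\times N$ grid prescribes a route through every subset of the grid. We prove that, for every order, one of these routes is longer than the shortest route by a factor of at least $c(\log N)^{2/3}(\log\log N)^{-4/3}$. The exponent $2/3$ is sharp. The previously published bounds for the grid had exponents $1/6$ and $1$. Earlier lower bounds sample the order along random lines. We optimize over curves instead, in a way that resembles the mass of intervals from the H\"older Traveling Salesman theorem of Badger, Naples, and Vellis. The optimal values form Monge matrices, and we show that a discrete area attached to these matrices drops by a definite amount at a positive proportion of scales.
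\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Traveling Salesman problem asks for a shortest route through a given finite set. In the \emph{universal} version \cite{PB,JLNRS}, the salesman must order all possible sites before learning which ones are to be visited, and must then follow that order. Let $\prec$ be a linear order on $G_N=\{0,\dots,N-1\}^2$. For $S=\{x_1\prec\dots\prec x_n\}\subset G_N$, put
\[\cost(S):=\sum_{i=1}^{n-1}|x_{i+1}-x_i|,\]
and let $\tsp(S)$ be the length of a shortest path through $S$. The best possible competitive ratio is
\[R(N):=\min_{\prec}\ \max_{\card S\geq2}\ \frac{\cost(S)}{\tsp(S)}.\]
Platzman and Bartholdi \cite{PB} used a space-filling curve to show that $R(N)\lesssim\log N$, and Bertsimas and Grigni \cite{BG} conjectured that no order does better. Christodoulou and Sgouritsa \cite{CS} disproved this by a factor of $\log\log N$. The lower bound below is due to Hajiaghayi, Kleinberg, and Leighton.

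\begin{known}[\cite{HKL,CS}]
For large $N$,
\[\left(\frac{\log N}{\log\log N}\right)^{1/6}\lesssim R(N)\lesssim\frac{\log N}{\log\log N}.\]
\end{known}

Kravaris \cite{Kr} raised the exponent $1/6$ to $1/2$ for orders on the whole square $[0,1]^2$, measured against the size of $S$ and with a constant depending on the order. As he points out, his argument leaves the gap for the grid unchanged. In this paper, we determine the exponent of $R(N)$.

\subsection{Universal Traveling Salesman theorems}
Our main result is the following lower bound.

\begin{thm}[Lower bound]\label{thm:lower}
There is a universal constant $c>0$ such that for all $N\geq16$ and every linear order on $G_N$, some $S\subset G_N$ with at least two points satisfies
\[\cost(S)\geq c\,\frac{(\log N)^{2/3}}{(\log\log N)^{4/3}}\,\tsp(S).\]
\end{thm}

To show that the exponent cannot be raised, we also analyze one explicit order.

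\begin{thm}[Sharpness]\label{thm:upper}
For all $N\geq16$, we have $R(N)\lesssim(\log N)^{2/3}\log\log N$.
\end{thm}

Restricting an order on a cube to a planar grid of side $\lfloor\sqrt n\rfloor$ gives the second half of the next statement, which improves the bound in \cite{Kr}.

\begin{cor}
We have $R(N)=(\log N)^{2/3+o(1)}$. Moreover, for every linear order on $[0,1]^d$, $d\geq2$, and every $n\geq256$, some set of at most $n$ points has $\cost/\tsp\geq c(\log n)^{2/3}(\log\log n)^{-4/3}$, where $c>0$ is universal.
\end{cor}

We do not determine the power of $\log\log N$. The order in Theorem \ref{thm:upper} depends on $N$, so it does not bear on the form of the Bertsimas--Grigni conjecture that concerns one fixed order on the square.

\subsection{Overview of the proof of Theorem \ref{thm:lower}}
We begin with a heuristic. Suppose that an order has ratio at most $K$. At a given place and scale, a typical line is traversed in one of two directions, and there is a critical slope at which the direction changes. A curve that zigzags across the critical slope makes the salesman double back, which adds a constant to the ratio. Let $G_k(v)$ be the largest ratio that a curve of mean slope $v$ can extract from $k$ scales. This function should be concave and bounded by $K$, and each new scale should raise it by a constant at the critical slope. Such a change adds $\gtrsim\sqrt K$ to $K\int G_k+\int(G_k')^2$, a quantity of size $O(K^2)$. So there can be only $O(K^{3/2})$ scales.

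The critical slope varies from place to place, and good curves must adapt to it on every scale. Our way of handling this resembles the central device of Badger, Naples, and Vellis \cite{BNV}. They define the \emph{mass} of an interval as a supremum over all of its refinements. Mass is then automatically superadditive, and it can be estimated one generation at a time, with a quadratic price for bending. In \S\ref{sec:action}, we likewise optimize over all refinements of a chord. We keep the endpoints as variables and call the result the \emph{action}. Because planar curves cross, the action is close to a Monge matrix. A Monge matrix is the crossing metric of a family of \emph{wires}, and the number of crossings among the wires replaces the quantity in the heuristic.

It remains to show that this number drops. The reward for doubling back is nonlocal, and it destroys the Monge property at the scale where it is earned. We therefore steer the wires by a local bonus, which favors one direction of travel for a while and then the other. In \S\ref{sec:two}, we continue the same past with the two opposite bonuses, and we show that many wires must double back or bend in one of the two futures. Choosing between the futures by a fair coin cancels the effect of the bonus itself.

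\subsection{Related work}
Adding up backtracks over many scales goes back to \cite{BG,HKL}. Locating a backtrack at a point that precedes its surroundings is the approach of \cite{HKL,Kr}. Eades and Mestre \cite{EMe} proved a logarithmic lower bound for hierarchical orders. For other metric spaces, see \cite{JLNRS,BCK,EMi}.

Our area is a discrete Holmes--Thompson area, and its monotonicity is modeled on theorems of Burago and Ivanov \cite{BI} and Ivanov \cite{Iv}. Cossarini \cite{Co} developed a discrete theory in terms of crossings of curves. The description of min-plus products of Monge matrices by wires is close to Tiskin's seaweed braids \cite{Ti}. We prove what we need in Appendix \ref{sec:appendix}, so the proof of Theorem \ref{thm:lower} is self-contained. The proof of Theorem \ref{thm:upper} uses Jones' theorem \cite{Jo}.

\part{Proof of the Lower Bound}

In \S\ref{sec:prelim}, we define the direction in which the order traverses a path, and we show that it rarely changes from one scale to the next. In \S\ref{sec:action}, we introduce the action and bound the loss of area in one generation from below. The main geometric argument is in \S\ref{sec:two}, and we assemble the proof in \S\ref{sec:proof}.

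\section{Preliminaries}\label{sec:prelim}

The constants in $\lesssim$, $\simeq$, and $O(\cdot)$ are universal unless a subscript says otherwise. We may assume that $N$ is large. A small universal constant $\e>0$ will be fixed in \S\ref{sec:two}, and a small universal constant $c_*>0$ in \S\ref{sec:proof}.

\subsection{Scales and paths}
Fix an order on $G_N$. Let $B=2^q$ be the least power of $2$ exceeding $(\log N)^3$, and let $M$ be the largest integer with $B^{9M+10}\leq N$. Keeping $B$ and $M$, we pass to a subgrid and assume that $N=B^{9M+10}$. Note that $q\simeq\log\log N$, $M\simeq\log N/q$, and $B\geq M^3$. Let $K$ be the largest power of $4$ with
\begin{equation}\label{eq:K}
K^{3/2}\leq c_*M/q,
\end{equation}
and put $\w:=K^{-1/2}$. To prove Theorem \ref{thm:lower}, it suffices to derive a contradiction from the assumption
\begin{equation}\label{eq:assume}
\cost(S)\leq K\tsp(S)\quad\text{for all }S\subset G_N.
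\end{equation}

The \emph{rank} of a grid point is its position in the order. Extend the rank to $\Z^2$ by reflecting in the sides of $[-\frac12,N-\frac12]^2$. The extension has period $2N$ in each variable, and the map that folds $\Z^2$ onto $G_N$ is $1$-Lipschitz. For $0\leq k\leq M$, put
\[\rho_k=B^{9k+1},\quad \delta_k=B\rho_k,\quad h_k=B^2\rho_k,\quad s_k=B^3\rho_k,\quad H_k=B^5\rho_k,\quad \ell_k=B^6\rho_k.\]
Thus $\rho_{k+1}=B^3\ell_k$, and larger $k$ means a coarser scale.

We call the first coordinate \emph{time}, and all times are integers. An interval $[jl,(j+1)l)$ is a \emph{$k$-step} if $l=\rho_k$, a \emph{$k$-block} if $l=h_k$, and a \emph{$k$-segment} if $l=\ell_k$. The \emph{core} $J^\circ$ of a $k$-segment $J$ is obtained by removing an interval of length $2H_k$ from each end. A \emph{path} on $U=[a,b)$ is any map $\g:\{a,\dots,b\}\to\Z$. Its slope and variation are
\[v(U):=\frac{\g(b)-\g(a)}{|U|},\qquad \Var_U\g:=\sum_{t\in U}|\g(t+1)-\g(t)|.\]

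\subsection{Signs}
A \emph{$k$-square} is a product of two $k$-steps. Let $g_k(x)$ be the least rank of a point within $\ell^\infty$ distance $\delta_k$ of the $k$-square containing $x$. For a path $\g$, put $\phi_k(t):=g_k(t^*,\g(t^*))$, where $t^*$ is the first time in the $k$-step containing $t$.

\begin{definition}[signs]
A time $t'$ is a \emph{left (right) $k$-neighbor} of $t$ if its $k$-block lies between $2$ and $H_k/h_k$ places to the left (right) of the $k$-block of $t$. A side of $t$ is \emph{active} at level $k$ if it contains a $k$-neighbor $t'$ with $\phi_k(t')\leq\phi_k(t)$. Put $\s_k(t)=1$ if only the left side is active, $\s_k(t)=-1$ if only the right side is active, and $\s_k(t)=0$ otherwise.
\end{definition}

The sign $\s_k$ is constant on $k$-steps. On the core of a $k$-segment $J$, it depends only on $\g|J$. By definition,
\begin{equation}\label{eq:sign}
\s_k(t)=\pm1\quad\Longrightarrow\quad\phi_k(t)<\phi_k(t\pm u)\quad\text{for all }2h_k\leq u\leq H_k/2.
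\end{equation}
The next lemma is the only place where we use \eqref{eq:assume}.

\begin{lem}\label{lem:stable}
Let $k\leq M$ and let $U\subset[0,N)$ be an interval that is a union of $k$-segments. Let $\g,\g_0,\dots,\g_k$ be paths on $U$ with $|\g_i-\g|\leq\rho_i$, and compute $\phi_i$ and $\s_i$ from $\g_i$. Call $t$ \emph{$i$-stable} if it is at distance at least $2H_k$ from the ends of $U$ and $\s_i(t)=\s_{i-1}(t)\neq0$. Then
\[\sum_{i=1}^k\card\{t\in U:t\text{ is not $i$-stable}\}\lesssim K(|U|+\Var_U\g).\]
\end{lem}

\begin{proof}
We first discard three sets of times.
\begin{enumerate}
\item The $O(|U|/B)$ times within $2H_k$ of the ends of $U$.
\item The times $t$ such that $\g$ has variation greater than $\delta_i/2$ on $[t-2\rho_i,t+2\rho_i]$ for some $i$. There are $O(M\Var_U\g/B)$ of these.
\item The times at which neither side is active at some level $i$. For fixed $i$, two such times cannot be $i$-neighbors. Hence an interval of length $H_i/2$ contains at most $2h_i$ of them, and there are $O(M|U|/B)$ in all.
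\end{enumerate}
Each discarded time contributes at most $M$ to the sum. Since $B\geq M^3$, their total contribution is acceptable.

For each $i\leq k$ and each $i$-block in $U$, take the grid point whose rank is the minimum of $\phi_i$ on the block. Let $S$ be the set of these points. Before folding, the point chosen for an $i$-block lies within $O(\delta_i)$ of the graph of $\g$. Therefore
\[\tsp(S)\lesssim|U|+\Var_U\g+\sum_i\frac{|U|}{h_i}\delta_i\lesssim|U|+\Var_U\g.\]
Let $n(t)$ be the number of times that the ordered route through $S$ crosses the vertical line at $t+\frac12$. Then $\sum_tn(t)\leq\cost(S)\leq K\tsp(S)$.

Let $t$ be a remaining time and let $i<k$. Suppose that $t'=t$ or that $t'$ is an $i$-neighbor of $t$. Because $t$ was not discarded in (2), the set whose least rank is $\phi_i(t')$ lies inside the set whose least rank is $\phi_{i+1}(t)$. So $\phi_i(t')\geq\phi_{i+1}(t)$. If a side of $t$ is active at level $i$, it follows that $S$ has a point strictly on that side with rank in
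\[[\phi_{i+1}(t),\phi_i(t)).\]
Here we used that $h_i$ is much larger than $\delta_i$. These ranges are disjoint and ordered by $i$. Thus each level $i<k$ with two active sides forces a crossing, and so does each level $1\leq i<k$ with $\s_i(t)=-\s_{i-1}(t)\neq0$. All of these crossings are distinct. Hence $t$ fails to be $i$-stable for at most $2n(t)+1$ values of $i$.
\end{proof}

\subsection{Lines and favorable times}
For $v\in\w\Z\cap[-1,1]$ and $x=(t,y)\in\Z^2$, let $\s_k^v(x)$ be the sign at time $t$ of the path $t'\mapsto y_0+\lfloor vt'\rfloor$ that passes through $x$. Define $\s_k^\uparrow(x)$ like $\s_k^0(x)$, but with the two coordinates exchanged. We call $x$ \emph{upward} at level $k$ if $\s_k^\uparrow(x)=1$. In that case,
\begin{equation}\label{eq:up}
g_k(x)<g_k(x+(0,u))\quad\text{for all }2h_k\leq u\leq H_k/2.
\end{equation}
In this subsection, $x$ is uniformly distributed in $(\rho_k\Z\times\Z)\cap[0,N)^2$.

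\begin{lem}\label{lem:lines}
Let $v$ be one of these slopes or $\uparrow$. Let $\alpha_k^v$ be the maximum, over $u\in\rho_k\Z\times\Z$ with $|u|_\infty\leq H_k/4$, of the probability that $\s_k^v(x)=\s_k^v(x+u)\neq0$ fails. Then $\sum_{k<M}\alpha^v_k\lesssim K$.
\end{lem}

\begin{proof}
Let $v$ be a slope. Fix offsets $u_k=(u_k',u_k'')$ and put $z_k=u_k''-vu_k'$. Let $\g(t)=y_0+\lfloor vt\rfloor$ with $y_0$ uniform modulo $2N$. Put $\g_k=\g-\sum_{i<k}b_iz_i$, where the $b_i$ are independent fair bits. Then $\g_k=\g_{k+1}+b_kz_k$, and $\g_{k+1}$ is a uniformly random line independent of $b_k$.

Apply Lemma \ref{lem:stable} on $[0,N)$. For a random line $\g$ and a random time $t$, we find that the level $k$ signs of $\g$ and of $\g+z_k$ at $t$ are both nonzero and equal to the level $k+1$ sign of $\g$, outside events whose probabilities sum over $k$ to $O(K)$. The same holds at time $t+u_k'$, up to an error $O(1/B)$ for each $k$. Moreover, $t$ and $t+u_k'$ lie in the same $(k+1)$-step except with probability $O(1/B)$. This proves the claim, because the event in question depends on $t$ only through its $k$-step.

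When $v=0$, the argument allows arbitrary integer offsets and $\s_k^0$ is constant on $k$-squares. The vertical case follows by exchanging the coordinates.
\end{proof}

Given $k$ and a time $b\in\rho_k\Z$, put
\[W_m:=[b,b+2^ms_k)\qquad(0\leq m\leq q).\]
Let $\tau_0,\dots,\tau_q$ be independent, with $\tau_m$ uniform among the multiples of $\rho_k$ in the last quarter of $W_m$.

\begin{definition}[favorable times]\label{def:fav}
A height $y\in[0,N)$ is \emph{regular} for $b$ if there is a slope $v_0\in\w\Z\cap[-1,1)$ with the following property. For $z$ uniform in $[y-10Bs_k,y+10Bs_k)$ and each $m\in\{0,1,q\}$,
\[\Prob\big(\s_k^\uparrow(\tau_m,z)\neq1\big)\leq\e\w,\qquad \Prob\big(\s_k^{v_0}(\tau_m,z)\neq-1\text{ or }\s_k^{v_0+\w}(\tau_m,z)\neq1\big)\leq\e.\]
The time $b$ is \emph{favorable} if at least $N/12$ heights are regular for it. Let $p_k$ be the proportion of favorable times in $\rho_k\Z\cap[0,N)$.
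\end{definition}

\begin{lem}\label{lem:fav}
After rotating the grid by a multiple of $\pi/2$, we have $\sum_{k=1}^{M-1}p_k\geq M/20$.
\end{lem}

\begin{proof}
Put $d=H_k/8$, and consider the event
\[g_k(x+(d,d))>g_k(x)\quad\text{and}\quad g_k(x+(0,d))>g_k(x+(d,0)).\]
Rotations permute the four possible outcomes of these two comparisons cyclically. Ties and boundary effects have probability $O(1/B)$. So after a rotation, the event has probability at least $1/5$ on average over $k<M$.

Suppose that the event occurs. Below we discard events of probability $O_\e(\alpha_k^\uparrow/\w+\sum_v\alpha_k^v)$. By Lemma \ref{lem:lines} and \eqref{eq:K}, this bound has average $O_\e(K^{3/2}/M)=o(1)$.

By \eqref{eq:sign} and Lemma \ref{lem:lines}, we have $\s_k^1=1$ and $\s_k^{-1}=-1$ at both $x$ and $x+(d,-d)$. Hence
\[g_k(x+(d,-d))<g_k(x)<g_k(x+(d,d)),\]
and therefore $\s_k^\uparrow(x)=1$. All of the signs $\s_k^v(x)$ are nonzero, so there is a slope $v_0$ with $\s_k^{v_0}(x)=-1$ and $\s_k^{v_0+\w}(x)=1$. Write $x=(b,y)$. By Markov's inequality, applied to the probabilities that the signs at $(\tau_m,z)$ differ from those at $x$, the height $y$ is regular for $b$.

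Thus $y$ is regular with average probability at least $1/6$. That probability is at most $p_k+1/12$, and the lemma follows.
\end{proof}

We fix this rotation for the rest of Part I.

\section{Action of intervals}\label{sec:action}

\subsection{Rewards and credits}
Put $w(v):=\min\{1,(6-|v|)_+\}$, and let $\g$ be a path. The \emph{credit} of a $k$-segment $J$ is
\[\cred(J):=w(v(J))\sum_{t\in J^\circ}\s_k(t).\]
If $k\geq1$, the \emph{reward} of $J$ is
\[r(J):=w(v(J))\card\{t\in J^\circ:(\s_k(t),\s_{k-1}(t))\neq(\s_J,\s_J)\},\]
where $\s_J\in\{\pm1\}$ is chosen to minimize the right hand side. Both quantities depend only on $\g|J$ and are at most $|J|$ in absolute value.

\begin{lem}\label{lem:reward}
There is a universal integer $C_1$ such that every segment $J\subset[0,N)$ satisfies
\[|J|+\sum_{J'\subset J}r(J')\leq C_1K(|J|+\Var_J\g),\]
where the sum is over the segments of all levels in $J$.
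\end{lem}

\begin{proof}
Apply Lemma \ref{lem:stable} on $J$ with every $\g_i=\g$. An $i$-segment $J'\subsetneq J$ lies in one $(i+1)$-step, on which $\s_{i+1}$ is constant. Using this constant as a candidate for $\s_{J'}$, we see that $r(J')$ is at most the number of times in $J'$ that are not both $i$-stable and $(i+1)$-stable. Finally, $r(J)\leq|J|$.
\end{proof}

Let $\psi(v)=(v^2+49)/14$ for $|v|\leq7$ and $\psi(v)=|v|$ otherwise. This function is convex and $1$-Lipschitz, and $\psi(v)\geq|v|$. Put
\[Q:=8C_1K,\qquad P:=Q+2K\simeq K.\]
Let $1\leq k\leq M$ and $\theta\in\{0,\pm\frac14\}$. The \emph{action} of a path $\g$ on a $k$-step $E\subset[0,N)$ is
\begin{align*}
A_E^\theta(\g):={}&Q\sum_{t\in E}\max\{|\g(t+1)-\g(t)|,7\}+K\sum_{J'}|J'|\psi(v(J'))+K|E|\psi(v(E))\\
&-\sum_{J\subset E}r(J)-\theta\sum_{J'}\cred(J').
\end{align*}
Here $J'$ ranges over the $(k-1)$-segments in $E$, and $J$ ranges over the segments of levels $1,\dots,k-1$ in $E$. Let $a_E^\theta(y,y')$ be the infimum of $A_E^\theta$ over all paths from $y$ to $y'$.

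A \emph{kernel} is a function $L:\Z^2\to\R$ that is invariant under translation by $(2N,2N)$, equals $P|y'-y|$ when $|y'-y|$ is large, and has nonnegative \emph{density}
\[\lambda_L(y,y'):=L(y,y'+1)+L(y+1,y')-L(y,y')-L(y+1,y'+1).\]
For kernels $L$ and $L'$, put
\[\langle L,L'\rangle:=\sum_{0\leq y<2N}\ \sum_{y'\in\Z}L(y,y')\lambda_{L'}(y,y'),\qquad\area L:=\langle L,L\rangle.\]
The basic properties of kernels are collected in Appendix \ref{sec:appendix}.

\begin{lem}\label{lem:kernel}
For each $k$-step $E$ and each $\theta$, there is a kernel $L_E^\theta$ such that
\begin{enumerate}
\item $|L_E^\theta-a_E^\theta|\lesssim\rho_k/K$ everywhere;
\item $L_E^\theta(y,y')=P|y'-y|$ when $|y'-y|\geq8\rho_k$;
\item its density is at least $K/(28\rho_k)$ when $|y'-y|\leq6\rho_k$;
\item $0\leq\area L_E^\theta\lesssim K^2N\rho_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $a=a_E^\theta$, $\rho=\rho_k$, $\ell=\ell_{k-1}$, and $d=B^2\ell=\rho/B$.

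We first show that $a(y,y')=P|y'-y|$ when $|y'-y|\geq7\rho$. Say $y'>y$. A path whose increments are all at least $7$ has no rewards or credits, and its action is $P(y'-y)$. For an arbitrary path, all rewards and credits come from within the maximal segments $J$ with $|v(J)|<6$. On such a segment, let $V$ be the sum of $\max\{|\g(t+1)-\g(t)|,7\}$. Then
\[V-v(J)|J|\geq V/7\geq(|J|+\Var_J\g)/8.\]
By Lemma \ref{lem:reward}, the first term of the action exceeds $Q(y'-y)$ by at least the total of the rewards and credits. Since $\psi(v)\geq v$, the action is at least $P(y'-y)$.

Next, take paths $\g_1$ from $y$ to $y'+d$ and $\g_2$ from $y+d$ to $y'$. Choose a $(k-1)$-segment $J'$ with $\g_1\leq\g_2$ at its left end and $\g_1\geq\g_2$ at its right end. Choose a unit interval in $J'$ with the same property, and exchange the tails of the two paths there. By convexity, the first two terms of the action do not increase in total. Rewards and credits change only inside $J'$, and so by $O(M\ell)$. If $|y'-y|\leq7\rho$, the third term decreases in total by at least $Kd^2/(14\rho)=KB\ell/14$. Hence, in this range,
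\[a(y,y'+d)+a(y+d,y')-a(y,y')-a(y+d,y'+d)\geq Kd^2/(28\rho).\]
For all other $y,y'\in d\Z$, the left hand side vanishes.

Let $L_E^\theta$ be the bilinear interpolation of $a|(d\Z)^2$. It is a kernel satisfying (2) and (3). Moving an endpoint of a path by at most $d$ changes its action by $O(Pd+M\ell)=O(\rho/K)$, which gives (1). Finally, (4) follows from (2) and Lemma \ref{lem:A1}.
\end{proof}

\subsection{Refining one generation}
Until \S\ref{sec:proof}, fix $1\leq k\leq M-1$ and a $(k+1)$-step $I\subset[0,N)$ of length $T=\rho_{k+1}$. We drop the index $k$ from $\rho$, $h$, $s$, $H$, $g$, and $\phi$. The letter $E$ denotes a $k$-step in $I$.

Let $\bar v$ denote the point of $[-7,7]$ nearest to $v$. Then
\[\Psi(u,v):=\psi(u)-\psi(v)-\psi'(v)(u-v)\geq(\bar u-\bar v)^2/14.\]
Let $\g$ be a path on $I$. If $t$ lies in the $(k-1)$-segment $J'$ and in the $k$-segment $J$, put
\[\chi(t):=w(v(J))\,\mathbf 1\big[t\in J^\circ,\ (\s_k(t),\s_{k-1}(t))\neq(\s_J,\s_J)\big]+K\,\Psi(v(J'),v(J)).\]
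Write $\chi(U)=\sum_{t\in U}\chi(t)$. The first term records doubling back, and the second records bending. The linear parts of $\Psi$ cancel over each $J$, and $T\psi(v(I))\leq\sum_E\rho\,\psi(v(E))$. Therefore
\begin{equation}\label{eq:refine}
A_I^0(\g)\leq\sum_EA_E^0(\g)-\chi(I).
\end{equation}

\begin{lem}\label{lem:chi}
Let $J$ be a $k$-segment and let $U\subset J^\circ$ be an interval that is a union of $(k-1)$-segments $J'$. Then
\begin{gather}
K|U|\,(\bar v(U)-\bar v(J))^2\leq14\chi(U),\label{eq:bend}\\
\sum_{J'\subset U}\big|\cred(J')-\s_Jw(v(J))|J'|\big|\leq2\chi(U)+O(|U|/K).\label{eq:credit}
\end{gather}
\end{lem}

\begin{proof}
The first estimate holds because $\Psi$ is convex in its first variable. For the second, note that $|w(u)-w(v)|\leq|\bar u-\bar v|\leq K\Psi(u,v)+4/K$. After replacing $w(v(J'))$ by $w(v(J))$ in the credit, each time with $\s_{k-1}(t)\neq\s_J$ contributes at most $2w(v(J))$. The times outside the core of $J'$ contribute $O(|J'|/B)$.
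\end{proof}

\begin{definition}[schedules]
A \emph{pulse} with start $b\in\rho\Z$, index $m\in\{1,\dots,q\}$, and sign $\pm$ assigns a value $\theta_E$ to the steps in three consecutive intervals. The value is $0$ on $W_0$, it is $\pm\frac14$ on $W_m\setminus W_0$, and it is $\mp\frac14$ on the next interval of length $|W_m\setminus W_0|$. A \emph{schedule} consists of disjoint pulses, each contained in the core of a $k$-segment in $I$, with $\theta_E=0$ elsewhere.
\end{definition}

The values $\theta_E$ sum to zero over each pulse. So \eqref{eq:credit} shows that, for every schedule and every path,
\begin{equation}\label{eq:cancel}
\Big|\sum_EA_E^{\theta_E}(\g)-\sum_EA_E^0(\g)\Big|\leq\tfrac12\chi(I)+O(T/K).
\end{equation}

\subsection{Wires and the loss of area}
Given a schedule, apply Lemma \ref{lem:A2} to the kernels $L_E^{\theta_E}$, taken in order. We obtain a measure space $(\Omega,\nu)$ of \emph{wires} $\xi$, their positions $\xi(\tau)$ at times $\tau\in\rho\Z$, and kernels $\C_{\tau,\tau'}$. The space $(\Omega,\nu)$ is the same for all schedules, and $\xi(\tau)$ depends only on the schedule before time $\tau$. Integrals over all wires are taken over one period, which has mass $4PN$.

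For $E=[\tau,\tau+\rho)$, write $\C_E=\C_{\tau,\tau+\rho}$. If $L$ is a kernel attached to an interval, $L(\xi)$ denotes its value at the positions of $\xi$ at the two ends of that interval. By Lemmas \ref{lem:kernel}(2) and \ref{lem:A2}(2), a wire moves by at most $8\rho$ in one step.

For each $E$, $y$, and $y'$, fix a path from $y$ to $y'$ whose action $A^0_E$ is within $1$ of the infimum. Make these choices periodically. They turn each wire $\xi$ into a path $\g_\xi$ on $I$, and we write $\chi_\xi$ for its function $\chi$. Define the \emph{deficits}
\[e_E(\xi):=\big(A_E^{\theta_E}(\g_\xi)-\C_E(\xi)\big)_+,\qquad D_E:=\langle L_E^{\theta_E},L_E^0\rangle-\langle\C_E,L_E^0\rangle\geq0.\]

\begin{prop}\label{prop:loss}
Suppose that the schedule is random and that $\E\,\theta_E=0$ for each $E$. Then
\[\E\left[\int\Big(\chi_\xi(I)+\sum_Ee_E(\xi)\Big)d\nu+\sum_ED_E\right]\leq3\Big(\sum_E\area L_E^0-\area L_I^0\Big)+O(NT).\]
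\end{prop}

\begin{proof}
A pointwise error $O(T/K)$ integrates to $O(NT)$. The errors in Lemmas \ref{lem:A1}(3) and \ref{lem:A2}(3), summed over all steps, are also within these bounds.

Let $F$ be the min-plus product of the kernels $L_E^{\theta_E}$. Concatenating nearly optimal paths for the actions $A_E^{\theta_E}$ and using \eqref{eq:refine} and \eqref{eq:cancel}, we get
\begin{equation}\label{eq:valid}
L_I^0\leq F+O(T/K).
\end{equation}
The endpoints of the wires have law $\lambda_F$. Hence
\[\area L_I^0\leq\langle F,L_I^0\rangle+O(NT)=\langle L_I^0,F\rangle+O(NT)=\int L_I^0(\xi)\,d\nu+O(NT).\]
On a single step, the positions of the wires have law $\lambda_{\C_E}$, so
\[\int L_E^0(\xi)\,d\nu=\langle L_E^0,\C_E\rangle=\langle L_E^{\theta_E},L_E^0\rangle-D_E+O(P^2N).\]
The function $a_E^\theta$ is concave in $\theta$, being an infimum of affine functions. Therefore $\E L_E^{\theta_E}\leq L_E^0+O(\rho/K)$ pointwise. Put $\Gamma(\xi):=\sum_EL_E^0(\xi)-L_I^0(\xi)$. We have shown that
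\begin{equation}\label{eq:Gamma}
\E\left[\int\Gamma\,d\nu+\sum_ED_E\right]\leq\sum_E\area L_E^0-\area L_I^0+O(NT).
\end{equation}

By \eqref{eq:refine}, $\chi_\xi(I)\leq\Gamma(\xi)+O(T/K)$. Next, $A_E^{\theta_E}(\g_\xi)\geq\C_E(\xi)-O(\rho/K)$, and $\sum_E\C_E(\xi)\geq F(\xi)$ by Lemma \ref{lem:A2}(3). Thus \eqref{eq:cancel} and \eqref{eq:valid} give
\[\sum_Ee_E(\xi)\leq\sum_EL_E^0(\xi)+\tfrac12\chi_\xi(I)-F(\xi)+O(T/K)\leq\Gamma(\xi)+\tfrac12\chi_\xi(I)+O(T/K).\]
Hence $\chi_\xi(I)+\sum_Ee_E(\xi)\leq3\Gamma(\xi)+O(T/K)$, and the proposition follows from \eqref{eq:Gamma}.
\end{proof}

\section{Two continuations of a schedule}\label{sec:two}

Fix a favorable time $b$ such that $[b,b+2Bs)$ lies in the core of a $k$-segment $J\subset I$, and fix the schedule before time $b$. For each sign, consider the \emph{continuation} with $\theta=0$ on $W_0$ and $\theta=\pm\frac14$ on $W_q\setminus W_0$. We mark objects belonging to the two continuations by superscripts $\pm$. In particular, $\xi^+(\tau)=\xi^-(\tau)$ for all $\tau\leq b+s$.

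\subsection{Tests}
Recall the random times $\tau_m$. Let $U_0$ be the step that starts at $\tau_0$, and let $U_m=[\tau_{m-1},\tau_m)$ for $m\geq1$. Note that $|U_m|\geq|W_m|/4$ for $m\geq1$.

For $1\leq m\leq q$, a wire \emph{passes test $m$} in a given continuation if its path has the following properties.
\begin{enumerate}
\item[\textbf{(T1)}] $\sum_{E\subset W_m}e_E\leq\e|W_m|$.
\item[\textbf{(T2)}] $|\bar v(U_m)-\bar v(U_{m-1})|\leq\w$.
\item[\textbf{(T3)}] If $|v(U_m)|\leq4$, then there is $\s\in\{\pm1\}$ such that
\[\sum_{J'\subset W_m}\big|\cred(J')-\s|J'|\big|\leq\e|W_m|\quad\text{and}\quad\s\,(\phi(\tau_m)-\phi(\tau_{m-1}))>0,\]
where $J'$ ranges over $(k-1)$-segments.
\end{enumerate}
Test $m$ depends only on the schedule up to the end of $W_m$. Let $f_m^\pm$ be the expected mass, per period, of the wires that fail test $m$ in the continuation $\pm$. Put $f_0:=\E D_{U_0}/\rho$. These expectations are over the times $\tau_m$.

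\begin{lem}\label{lem:tests}
Suppose that the schedule is completed in any way that has a pulse with start $b$, index $m$, and sign $\pm$. Then
\[\int\Big(\chi_\xi(W_m)+\sum_{E\subset W_m}e_E(\xi)\Big)d\nu\gtrsim_\e|W_m|f_m^\pm,\qquad\sum_{E\subset W_0}D_E\geq sf_0/4.\]
\end{lem}

\begin{proof}
The second claim is immediate. For the first, fix a wire and write the integrand as $z|W_m|$. It suffices to show that the wire fails test $m$ with probability $O_\e(z)$. We may assume that $z$ is smaller than a constant depending on $\e$.

Then (T1) holds. Since $K\w^2=1$, estimate \eqref{eq:bend} gives $|\bar v(U)-\bar v(J)|\leq\w/2$ for $U=U_m$, and for $U=U_{m-1}$ if $m\geq2$. If $m=1$, the same holds for $U=U_0$ except with probability $O(z)$, by Markov's inequality. This gives (T2).

If $|v(U_m)|\leq4$, then $|v(J)|\leq5$ and $w(v(J))=1$. The first part of (T3) follows from \eqref{eq:credit} with $\s=\s_J$. Except with probability $O(z)$, we also have $\s_k(\tau_{m-1})=\s_k(\tau_m)=\s_J$. The second part then follows from \eqref{eq:sign}.
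\end{proof}

\subsection{Many wires fail}

\begin{prop}\label{prop:fail}
If $\e$ is a small enough universal constant, then
\[f_0+\sum_{m=1}^q(f_m^++f_m^-)\geq\e\sqrt K\,N.\]
\end{prop}

\begin{proof}
Suppose not. We say that a wire \emph{starts} at $\xi(\tau_0)$, which is the same in both continuations. Put $\Delta=\tau_1-\tau_0\in[s/2,5s/4]$.

\medskip
\emph{Step 1: colors.} Call a wire \emph{good} if $|v(U_0)|\leq3$, it passes all tests in both continuations, and in both continuations its points at times $\tau_0,\tau_1,\tau_q$ are upward. Call it \emph{faulty} if it fails a test, or if $|v(U_0)|\leq3$ and it is not good.

If a wire with $|v(U_0)|\leq3$ passes all tests, then $|v(U_m)|\leq3+q\w\leq4$ for all $m$. So (T3) applies for every $m$. The signs in (T3) agree for consecutive $m$, because $W_{m-1}$ is half of $W_m$. They agree for the two continuations, because the credits on $W_0$ are the same. We call this common sign the \emph{color} of the wire. In both continuations, the numbers $\phi(\tau_m)$ increase with $m$ for color $+$ and decrease for color $-$.

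\medskip
\emph{Step 2: clean lanes.} Choose $\simeq N/(Bs)$ regular heights $y$ that are $20Bs$ apart. Each comes with a slope $v_0$ and with intervals
\[Y=[y,y+Bs),\qquad Y^*=[y-10Bs,y+10Bs).\]
Divide each $Y$ into \emph{lanes} of length $100\w s$, ignoring a remainder, and divide each lane into $100$ \emph{slots} of length $\w s$. There are $\simeq N/(\w s)$ lanes in all. Call $z\in Y$ a \emph{marker} if
\begin{gather*}
(\tau_0,z)\text{ and }(\tau_1,z+(v_0+\w)\Delta)\text{ are upward},\\
\s_k^{v_0+\w}(\tau_0,z)=1,\qquad\s_k^{v_0}(\tau_1,z+v_0\Delta)=-1.
\end{gather*}
Let $\lambda$ be the density of $L^0_{U_0}$, let $G=L_{U_0}^0-\C_{U_0}\geq0$, and put $c_0=1/2000$. A lane is \emph{clean} if
\begin{enumerate}
\item[\textbf{(L1)}] each of its slots contains a marker;
\item[\textbf{(L2)}] the faulty wires that start in it have mass at most $c_0s$;
\item[\textbf{(L3)}] the sum of $\lambda G$ over all pairs with first coordinate in the lane is at most $c_0s\rho$.
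\end{enumerate}

The expected proportion of lanes that violate (L1) is $O(\e)$, by Definition \ref{def:fav}. The same holds for (L3), because $f_0\leq\e N/\w$. For (L2), the wires that fail a test have expected mass at most $\e N/\w$. Any other faulty wire that starts in $Y$ passes through a point of $\{\tau_0,\tau_1,\tau_q\}\times Y^*$ that is not upward. In each continuation, the wires through one point have mass $2P$. So these wires have expected mass $O(P\e\w Bs)$, which is $O(\e P\w^2s)=O(\e s)$ per lane. Hence (L2) also fails for an expected proportion $O(\e)$ of the lanes.

If $\e$ is small, we can therefore fix the times $\tau_m$ and one interval $Y$ in which at least half of the lanes are clean.

\medskip
\emph{Step 3: a closest pair.} Fix a clean lane in $Y$. We claim that a good wire starting in one of the slots $3,\dots,98$ satisfies, in either continuation,
\begin{equation}\label{eq:color}
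v(U_1)\geq v_0+8\w\ \Rightarrow\ \text{color }+,\qquad v(U_1)\leq v_0-8\w\ \Rightarrow\ \text{color }-.
\end{equation}
Let $y$ and $y'$ be its positions at $\tau_0$ and $\tau_1$. In the first case, take a marker $z$ two slots above $y$, and put $z'=z+(v_0+\w)\Delta$. Then $z-y\geq\w s$ and $y'-z'\geq7\w\Delta-3\w s\geq\w s/2$. By \eqref{eq:sign} and \eqref{eq:up},
\[g(\tau_0,y)<g(\tau_0,z)<g(\tau_1,z')<g(\tau_1,y').\]
In the second case, take a marker $z$ two slots below $y$, and put $z'=z+v_0\Delta$. The same facts give the chain with all inequalities reversed. This proves \eqref{eq:color}.

Next, fix a slot and a number $u\in\w\Z$ with $|u|\leq2$. Let $\Pi$ be the set of pairs $(y,y')$ with $y$ in the slot and $(y'-y)/\rho\in[u,u+4\w]$. Let $\pi$ be the density of $\C_{U_0}$, which is the law of the wires on $U_0$. By Lemma \ref{lem:kernel}(3), a square $Z\subset\Pi$ of side $\w\rho$ has $\lambda(Z)\geq\rho/28$. Also $\pi(Z)$ is at least $\lambda(Z)$ minus the values of $G$ at two corners of $Z$. There are at least $\w^2s\rho$ such squares with all corners in $\Pi$, and each point lies in at most $(\w\rho)^2$ of them. Summing over the squares and using (L3),
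\[\pi(\Pi)\geq\frac s{28}-\frac2{(\w\rho)^2}\sum_\Pi G\geq\frac s{28}-\frac{56}\rho\sum_\Pi\lambda G>c_0s.\]
By (L2), some good wire starts in the slot and has $v(U_0)\in[u,u+4\w]$.

Call a pair $(\eta,\zeta)$ of good wires starting in slots $20,\dots,80$ \emph{admissible} if $\eta$ has color $+$, $\zeta$ has color $-$, and
\[\eta(\tau_0)\leq\zeta(\tau_0),\qquad\eta^-(\tau_1)\leq\zeta^+(\tau_1).\]
Admissible pairs exist. Indeed, take $\eta$ from slot $20$ with $u=v_0+9\w$ and $\zeta$ from slot $80$ with $u=v_0-13\w$. Their colors are correct by (T2) and \eqref{eq:color}. They start at least $59\w s$ apart, and they approach each other by at most $28\w\Delta\leq35\w s$.

Choose an admissible pair that minimizes $\zeta(\tau_0)-\eta(\tau_0)$. From now on, $\eta$ follows the continuation $-$ and $\zeta$ follows the continuation $+$. Thus each wire follows the continuation that penalizes its color. Put
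\begin{gather*}
\Omega_0:=\{\xi:\eta(\tau_0)\leq\xi(\tau_0)<\zeta(\tau_0)\},\\
\Omega_1:=\{\xi\in\Omega_0:\xi^-(\tau_1)<\zeta(\tau_1)\text{ and }\xi^+(\tau_1)\geq\eta(\tau_1)\}.
\end{gather*}
Suppose that $\xi\in\Omega_1$ is not faulty. By \eqref{eq:color}, applied to $\eta$ and $\zeta$, the slope of $\xi^-$ on $U_1$ is at most $v_0+O(\w)$, and that of $\xi^+$ is at least $v_0-O(\w)$. By (T2), $|v(U_0)|\leq3$, so $\xi$ is good. If its color is $-$, then $(\eta,\xi)$ is a closer admissible pair. If its color is $+$, then $(\xi,\zeta)$ is a closer admissible pair, unless $\xi(\tau_0)=\eta(\tau_0)$. Therefore
\begin{equation}\label{eq:split}
\nu(\Omega_1)\leq c_0s+2P.
\end{equation}

\medskip
\emph{Step 4: the pair stays apart.} We claim that
\begin{equation}\label{eq:apart}
\zeta(\tau)-\eta(\tau)>\e(\tau-b)/P\quad\text{for all }\tau\in\rho\Z\cap[\tau_1,\tau_q].
\end{equation}
Otherwise, let $\tau_*$ be the first time at which this fails, and put $s_*=\tau_*-b\geq3s/2$. Abbreviate the positions of $\eta$ at $\tau_0,\tau_1,\tau_*$ by $\eta_0,\eta_1,\eta_*$, and similarly for $\zeta$. Since wires move by at most $8\rho$ per step, $P|\zeta_*-\eta_*|\leq\e s_*$. There is an $m$ with $[b,\tau_*)\subset W_m$ and $|W_m|\leq2s_*$.

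Let $A^\pm$ be the sum of the actions of the continuation $\pm$ over the steps in $[\tau_0,\tau_*)$. By (T1) and Lemma \ref{lem:A2}(3),
\[A^-(\g_\eta)\leq\C^-_{\tau_0,\tau_*}(\eta_0,\eta_*)+2\e s_*+O(s_*/K).\]
By Lemma \ref{lem:A2}(2) and the fact that kernels are $P$-Lipschitz,
\[A^-(\g_\zeta)\geq\C^-_{\tau_0,\tau_1}(\zeta_0,\zeta_1)+\C^-_{\tau_1,\tau_*}(\zeta_1,\eta_*)-\e s_*-O(s_*/K).\]
Each value of $\C^-$ is half the mass of the wires that change sides. We thus compare the number $n_1$ of changes of side of $\xi^-$ along $(\eta_0,\eta_*)$ with the number $n_2$ along $(\zeta_0,\zeta_1,\eta_*)$. If $\xi\notin\Omega_0$, then $n_1\leq1$ has the same parity as $n_2$, so $n_1-n_2\leq0$. If $\xi\in\Omega_0$, then $n_1-n_2$ is odd. It is positive only if $n_2=0$, which forces $\xi^-(\tau_1)<\zeta_1$. Hence
\[A^-(\g_\eta)-A^-(\g_\zeta)\leq\int_{\Omega_0}\big(\mathbf1[\xi^-(\tau_1)<\zeta_1]-\tfrac12\big)d\nu+3\e s_*+O(s_*/K).\]
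The symmetric argument in the other continuation gives
\[A^+(\g_\zeta)-A^+(\g_\eta)\leq\int_{\Omega_0}\big(\mathbf1[\xi^+(\tau_1)\geq\eta_1]-\tfrac12\big)d\nu+3\e s_*+O(s_*/K).\]
Because the continuations have a common past, both integrals are over the same set $\Omega_0$. Their sum is at most $\nu(\Omega_1)$.

On the other hand, $A^--A^+$ is half the total credit on $[b+s,\tau_*)$, an interval of length at least $s_*/3$. By (T3), the sum of the two left hand sides is at least $s_*/3-2\e s_*$. Therefore
\[\nu(\Omega_1)\geq(1/3-9\e)s_*\geq s/4,\]
contrary to \eqref{eq:split}. This proves \eqref{eq:apart}.

\medskip
\emph{Step 5: there is not enough room.} By \eqref{eq:apart}, each clean lane in $Y$ yields an interval $[\eta(\tau_q),\zeta(\tau_q)]\subset Y^*$ of length at least $\e Bs/(2P)$. Let $(\eta,\zeta)$ come from one clean lane and $(\eta',\zeta')$ from a higher one. By the colors and \eqref{eq:up},
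\[g(\tau_q,\zeta(\tau_q))<g(\tau_0,\zeta(\tau_0))<g(\tau_0,\eta'(\tau_0))<g(\tau_q,\eta'(\tau_q)).\]
The point $(\tau_q,\eta'(\tau_q))$ is upward, so \eqref{eq:up} forces $\eta'(\tau_q)>\zeta(\tau_q)-2h$. Thus the intervals overlap by at most $2h$, and there are $O(P/\e)$ of them. But $Y$ contains $\gtrsim B/\w$ clean lanes, and $B\geq M^3\geq K^3$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:proof}

Fix $\e$ as in Proposition \ref{prop:fail}. Given $k$ and $I$, we build a random schedule by scanning the times $b\in\rho\Z\cap I$ from left to right. If $b$ is not favorable, or if $[b,b+2Bs)$ does not lie in the core of a $k$-segment, we put $\theta=0$ on the next step and move on.

Otherwise, Proposition \ref{prop:fail} gives an index $m$, depending only on the schedule so far, with
\[f_0\mathbf1[m=1]+f_m^++f_m^-\geq\e\sqrt KN/q.\]
We insert a pulse with start $b$ and index $m$, choose its sign by a fair coin, and resume the scan after the pulse. By construction, $\E\,\theta_E=0$ for every step $E$.

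A pulse has length at most $2|W_m|$. By Lemma \ref{lem:tests}, its expected contribution to the left hand side in Proposition \ref{prop:loss}, given the past, is $\gtrsim\sqrt KN/q$ times its length. The pulses cover every step that begins at a favorable time, apart from steps of total length $O(T/B)$ near the ends of $k$-segments.

Let $\Phi_k$ be the sum of $N^{-2}\area L_E^0$ over all $k$-steps $E\subset[0,N)$. Summing Proposition \ref{prop:loss} over $I$, we find a universal $c>0$ with
\[\Phi_k-\Phi_{k+1}\geq c\sqrt K\,p_k/q-O(1)\qquad(1\leq k\leq M-1).\]
By Lemma \ref{lem:kernel}(4), $\Phi_1\lesssim K^2$ and $\Phi_M\geq0$. So Lemma \ref{lem:fav} yields
\[M\sqrt K/q\lesssim K^2+M.\]
Since $\sqrt K/q\to\infty$, it follows that $K^{3/2}\gtrsim M/q$. This contradicts \eqref{eq:K} if $c_*$ is small enough. Hence \eqref{eq:assume} is false. As $K\simeq(\log N)^{2/3}(\log\log N)^{-4/3}$, the proof is complete.\qed

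\part{Sharpness of the Exponent}

We now prove Theorem \ref{thm:upper}. The order sweeps across strips whose direction turns slowly from one scale to the next. As in \cite{BNV}, we refine a polygonal route one generation at a time and estimate the excess length in thin tubes. The notation of this part is independent of Part I.

\section{A slowly rotating order}

For a set $\Gamma\subset\R^2$ and a square $Q$, let $\beta_\Gamma(Q)\diam Q$ be the width of a narrowest strip containing $\Gamma\cap Q$.

\begin{atst}[\cite{Jo}]
If $\Gamma\subset\R^2$ is a curve of length $L$, then $\sum_Q\beta_\Gamma(3Q)^2\diam Q\lesssim L$, where the sum is over all dyadic squares.
\end{atst}

\subsection{The order and its excess}
Assume that $N$ is large, and put
\[m=\lceil(\log N)^{1/3}\rceil,\quad\alpha=\pi/m,\quad n_k=(\cos k\alpha,\sin k\alpha),\quad R_k=2m2^{-k},\quad\mu=\lceil9\log_2m\rceil.\]
The \emph{cuts} of level $k\geq0$ are the lines on which $\langle x,n_k\rangle\in2^{-k}\Z$. Scale the grid by $1/N$ and translate it off all cuts. Order its points lexicographically by the sequence
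\[\big(\lfloor2^k\langle x,n_k\rangle\rfloor\big)_{k\geq0}.\]

A \emph{$k$-cell} is a component of the complement of the cuts of level at most $k$. For $k\geq1$, it has diameter at most $3\cdot2^{-k}/\sin\alpha\leq R_k$. Its extent in the direction $n_{k+1}$ is therefore $O(2^{-k})$, so it has $O(1)$ children. Every cut of level $k$ is also a cut of level $k+m$. Consequently, a disc of radius $O(R_k)$ meets $O(m)$ cuts of level at most $k$.

Let $S$ be a subset of the grid with at least two points, and let $\Gamma$ be a polygonal path through $S$ of length $L=\tsp(S)$. Let $k_0$ be least with $100R_{k_0}\leq\diam\Gamma$, and let $k_1\lesssim m^3$ be least with $100R_{k_1}\leq1/N$.

For each $k$-cell $C$ that meets $S$, choose points $a(C)$ and $b(C)$ of $S\cap C$ that minimize and maximize $\langle\cdot,n_k\rangle$. The \emph{$k$th route} visits these cells in order, passing through $a(C)$ and then $b(C)$. Let $C_1,\dots,C_j$ be the children of $C$ that meet $S$, in order. The \emph{excess} $e(C)$ is the length of the path
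\[a(C),\ a(C_1),\ b(C_1),\ \dots,\ a(C_j),\ b(C_j),\ b(C)\]
minus $|a(C)-b(C)|$. The $k_0$th route has $O(m^2)$ edges, and the $k_1$th route has length $\cost(S)$. Hence
\begin{equation}\label{eq:cost}
\cost(S)\lesssim m^2L+\sum_{k_0\leq k<k_1}\ \sum_{k\text{-cells }C}e(C).
\end{equation}

\begin{lem}\label{lem:excess}
We always have $e(C)\lesssim\diam(S\cap C)$. Suppose that $S\cap C$ lies in a strip of width $w$ parallel to a unit vector $u$, and that $\langle u,n_k\rangle$ and $\langle u,n_{k+1}\rangle$ are at least $\varphi>0$. Then $e(C)\lesssim w/\varphi$.
\end{lem}

\begin{proof}
The path has $O(1)$ edges, which gives the first claim. Each edge has nonnegative inner product with $n_k$ or with $n_{k+1}$. So its component $p$ along $u$ is at least $-w/\varphi$, and its length is at most $p+3w/\varphi$. The components $p$ sum to at most $|a(C)-b(C)|$.
\end{proof}

\subsection{Alignment}
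Let $Z_k$ be a maximal $R_k$-separated subset of $\Gamma$. For $z\in Z_k$, take a narrowest strip containing $\Gamma\cap B(z,10R_k)$. Let $\beta_zR_k$ be its width and $u_z$ its direction, and put $\varphi_z=|\langle u_z,n_k\rangle|$. Call $z$ \emph{flat} if $\beta_zR_k\leq2^{-k}$. Below, $\sum_{k,z}$ denotes a sum over $k_0\leq k<k_1$ and $z\in Z_k$. Jones' theorem gives
\begin{equation}\label{eq:jones}
\sum_{k,z}\beta_z^2R_k\lesssim L.
\end{equation}

\begin{lem}\label{lem:align}
We have $\displaystyle\sum_{k,\,z\text{ flat}}\frac{\alpha^2}{\alpha^2+\varphi_z^2}R_k\lesssim m^2L$.
\end{lem}

\begin{proof}
For $k\geq k_0$, choose nested partitions $\mathcal P_k$ of the path $\Gamma$ into arcs with diameters in $[R_k/3,R_k]$. To refine an arc, cut off initial arcs of diameter $R_k/3$ and absorb the remainder into the last one.

Call an arc of $\mathcal P_k$ \emph{folded} if its chord is shorter than $R_k/10$. The chords of its subarcs in $\mathcal P_{k+5}$ have total length at least $R_k/4$. Since inscribed polygons have length at most $L$, the sum of $R_k$ over all folded arcs of all levels is $O(L)$.

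Put $G(t)=\alpha^2/(\alpha^2+\cos^2t)$. Its mean $\bar G$ is $O(\alpha)$, and $|G'|\lesssim1/\alpha$. Also $G(t')\geq G(t)/3$ when $|t'-t|\leq\alpha$. Let $U$ be a periodic solution of $U'=(\bar G-G)/\alpha$ with $|U|\lesssim1$. Then $|U''|\lesssim m^2$ and
\[U(t-\alpha)-U(t)\geq G(t)/3-\bar G.\]
For a suitable $\Lambda\simeq m^2$, the function $F_k(v)=|v|(\Lambda+U(\arg v-k\alpha))$ is nonnegative and convex on $\R^2$, hence subadditive. Let $X_k$ be the sum of $F_k$ over the chords of $\mathcal P_k$. Then $0\leq X_k\lesssim m^2L$ and
\[X_{k+1}-X_k\geq\sum_{\text{chords }v\text{ of }\mathcal P_k}|v|\,\big(G(\arg v-k\alpha)/3-\bar G\big).\]
Summing over $k_0\leq k<k_1$ gives $\sum_k\sum_v|v|G(\arg v-k\alpha)\lesssim m^2L+k_1\alpha L\lesssim m^2L$.

Each arc of $\mathcal P_k$ contains $O(1)$ points of $Z_k$. If a flat $z$ lies on an arc that is not folded, then the chord of that arc is within angle $O(\alpha)$ of $\pm u_z$. The lemma follows.
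\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}
For $z\in Z_k$, let $e(z)$ be the total excess of the $k$-cells that meet $S\cap B(z,R_k)$. By \eqref{eq:cost}, it suffices to prove that $\sum_{k,z}e(z)\lesssim\mu m^2L$.

Let $K_z$ be the convex hull of $\Gamma\cap B(z,2R_k)$. Adding the perimeters of the pieces into which the cuts divide $K_z$, we get from Lemma \ref{lem:excess} that
\begin{equation}\label{eq:perim}
e(z)\lesssim R_k+(\text{total length in $K_z$ of the cuts of level at most $k$})\lesssim mR_k.
\end{equation}
Call $z$ \emph{exceptional} if $B(z,10R_k)$ meets two cuts of level at most $k-\mu$. Let $C_2$ be a large constant. There are three cases.

\medskip
\emph{Case 1: $z$ is exceptional.} The two cuts cannot be parallel, so they cross within distance $O(mR_k)$ of $z$. A disc of radius $2^{\mu-k}$ contains $O(m^2)$ such crossings, and each crossing accounts for $O(m^2)$ points $z$. If $2^{\mu-k}\leq L$, there are thus $O(m^4L2^{k-\mu})$ exceptional points in $Z_k$. By \eqref{eq:perim}, they contribute $O(m^62^{-\mu}L)=O(L/m^3)$, and these levels contribute $O(L)$ in all. There are at most $\mu$ other levels, and each contributes $O(mL)$.

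\medskip
\emph{Case 2: $z$ is not exceptional, and either $z$ is not flat or $\varphi_z<C_2\alpha$.} Parallel lines with spacing $d$ meet $K_z$ in total length $O(R_k+\beta_zR_k^2/d)$. Apply this to the levels $k-\mu+1,\dots,k$, and allow for one older cut. Then \eqref{eq:perim} gives $e(z)\lesssim(\mu+m\beta_z)R_k$. If $z$ is not flat, this is $O(\mu m^2\beta_z^2R_k)$, and we use \eqref{eq:jones}. If $z$ is flat, it is $O(\mu R_k)$, and we use Lemma \ref{lem:align}. The total is $O(\mu m^2L)$.

\medskip
\emph{Case 3: $z$ is not exceptional, $z$ is flat, and $\varphi_z\geq C_2\alpha$.} Put $r=2^{-k}/\varphi_z$, so that $100r\leq R_k$. Take a maximal $r$-separated subset of $\Gamma\cap B(z,R_k)$. It has $O(R_k/r)$ points. Fix one of them, $x$. If a $k$-cell $C$ meets $S\cap B(x,r)$, then $S\cap C\subset B(x,4r)$, because $C$ has extent at most $2^{-k}$ in the direction $n_k$.

Let $w_x\leq2^{-k}$ be the width of a narrowest strip containing $\Gamma\cap B(x,100r)$, and let $u$ be its direction. Since $\Gamma$ has a point at distance $100r$ from $x$, the angle between $u$ and $\pm u_z$ is at most $\varphi_z/40$. After a change of sign, $\langle u,n_k\rangle$ and $\langle u,n_{k+1}\rangle$ are therefore at least $\varphi_z/2$.

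The convex hull of $\Gamma\cap B(x,4r)$ has extent $O((1+i)2^{-k})$ in the direction $n_{k-i}$. So it meets $O(1)$ cuts of each level, and $O(\mu)$ cuts of level at most $k$ in all. Each cut increases the total width of the pieces, measured perpendicularly to $u$, by at most $w_x$. By Lemma \ref{lem:excess}, the cells that meet $S\cap B(x,r)$ have total excess $O(\mu w_x/\varphi_z)$.

Assign to the triple $(k,z,x)$ a dyadic square $Q$ with $\diam Q\simeq r$ and $B(x,100r)\subset3Q$. Then $w_x\lesssim\beta_\Gamma(3Q)\diam Q$. For fixed $Q$, there are $O(1)$ triples for each $k$, and they satisfy $\varphi_z\simeq2^{-k}/\diam Q$. So the sum of $\varphi_z^{-1}$ over the triples assigned to $Q$ is comparable to its largest term. By the Cauchy--Schwarz inequality, Jones' theorem, and Lemma \ref{lem:align}, the total in this case is at most a constant times
\[\mu\Big(\sum_Q\beta_\Gamma(3Q)^2\diam Q\Big)^{1/2}\Big(\sum_{k,z\text{ in Case 3}}\frac{R_k}{\varphi_z^2}\Big)^{1/2}\lesssim\mu L^{1/2}(m^4L)^{1/2}=\mu m^2L.\]

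\medskip
Since $\mu m^2\simeq(\log N)^{2/3}\log\log N$, the proof is complete.\qed

\appendix

\section{Monge kernels and wires}\label{sec:appendix}

We use the definitions preceding Lemma \ref{lem:kernel}. The \emph{min-plus product} of two kernels is $(L*L')(y,y')=\min_z[L(y,z)+L'(z,y')]$.

\begin{lem}\label{lem:A1}
Let $L$ and $L'$ be kernels.
\begin{enumerate}
\item Every row and every column of $\lambda_L$ sums to $2P$.
\item $L(y,y')$ is half the $\lambda_L$-mass of the pairs $(u,u')$ for which exactly one of $u\geq y$ and $u'\geq y'$ holds. Moreover, $L(y,y')\geq P|y'-y|$, and $L$ is $P$-Lipschitz in each variable.
\item $\langle L,L'\rangle=\langle L',L\rangle+O(P^2N)$.
\item $L*L'$ is a kernel.
\end{enumerate}
\end{lem}

\begin{proof}
Telescoping gives
\begin{equation}\label{eq:row}
L(a+1,y)-L(a,y)=P-\sum_{u<y}\lambda_L(a,u),
\end{equation}
and similarly for columns. This proves (1) and the Lipschitz bound. Summing once more, the quadrants $\{u\geq y,u'<y'\}$ and $\{u<y,u'\geq y'\}$ have masses $L(y,y')+P(y'-y)$ and $L(y,y')-P(y'-y)$. This proves (2).

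By (2), $2\langle L,L'\rangle$ is the $\lambda_L\otimes\lambda_{L'}$-mass, per period, of the pairs $((u,u'),(y,y'))$ that satisfy the condition in (2). That condition is symmetric unless $u=y$ or $u'=y'$. Such pairs have mass $O(P^2N)$, which gives (3).

For (4), the behavior for large $|y'-y|$ follows from (2). Let $z$ and $z'$ be minimizers for $(y,y'+1)$ and $(y+1,y')$. Use $\min\{z,z'\}$ for $(y,y')$ and $\max\{z,z'\}$ for $(y+1,y'+1)$. The total does not increase, because $\lambda_{L'}\geq0$ if $z\leq z'$, and because $\lambda_L\geq0$ otherwise.
\end{proof}

Let $L_0,\dots,L_{n-1}$ be kernels. Put $F_0(a,y)=P|y-a|$ and $F_{j+1}=F_j*L_j$. Let $\Omega=\Z\times[0,2P)$, and let $\nu$ be the product of counting measure and Lebesgue measure. The \emph{position} $\xi(j)$ of the \emph{wire} $\xi=(a,\kappa)\in\Omega$ is the integer $y$ with
\[\sum_{u<y}\lambda_{F_j}(a,u)\leq\kappa<\sum_{u\leq y}\lambda_{F_j}(a,u).\]
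Thus $\xi(0)=a$, the pair $(\xi(0),\xi(j))$ has law $\lambda_{F_j}$, and the wires with a given position at time $j$ have mass $2P$. For $i\leq j$, put
\[\C_{i,j}(y,y'):=\tfrac12\,\nu\{\xi:\text{exactly one of }\xi(i)\geq y\text{ and }\xi(j)\geq y'\text{ holds}\}.\]

\begin{lem}\label{lem:A2}
The following hold for all $i\leq j$, where an empty product means $F_0$.
\begin{enumerate}
\item $\C_{i,j}$ is a kernel, and its density is the law of $(\xi(i),\xi(j))$.
\item $\C_{i,j}(y,y')=\max_a[F_j(a,y')-F_i(a,y)]\leq(L_i*\dots*L_{j-1})(y,y')$.
\item For every wire $\xi=(a,\kappa)$,
\[0\leq\C_{i,j}(\xi(i),\xi(j))-\big[F_j(a,\xi(j))-F_i(a,\xi(i))\big]\leq2P.\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $L=L_i*\dots*L_{j-1}$ and
\[\Delta(a):=F_j(a,y')-F_i(a,y)=\min_z\big[F_i(a,z)-F_i(a,y)+L(z,y')\big].\]
Taking $z=y$ shows that $\Delta\leq L(y,y')$. Each expression in brackets is monotone in $a$, since $\lambda_{F_i}\geq0$. Hence $\Delta$ is unimodal. Its limits at the two ends are $\pm P(y'-y)$, so its total variation is $2\max\Delta$.

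By \eqref{eq:row},
\begin{equation}\label{eq:incr}
\Delta(a+1)-\Delta(a)=|\{\kappa:\xi(i)<y\}|-|\{\kappa:\xi(j)<y'\}|,\qquad\xi=(a,\kappa).
\end{equation}
Both sets are initial subintervals of $[0,2P)$. So the absolute value of this difference is the measure of their symmetric difference. The total variation of $\Delta$ is therefore $2\C_{i,j}(y,y')$, which proves (2).

In particular, $P|y'-y|\leq\C_{i,j}(y,y')\leq L(y,y')$. The density of $\C_{i,j}$ is read off from its definition, and (1) follows.

For (3), first take $(y,y')=(\xi(i),\xi(j)+1)$. Then \eqref{eq:incr} is negative at $a$, so $\Delta(a')\leq\Delta(a)$ for all $a'\geq a$. Next take $(y,y')=(\xi(i)+1,\xi(j))$. Then \eqref{eq:incr} is positive at $a$, so $\Delta(a')\leq\Delta(a)$ for all $a'\leq a$. Each of these two functions is uniformly within $P$ of the function $\Delta$ for $(\xi(i),\xi(j))$. That function therefore has maximum at most $\Delta(a)+2P$.
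\end{proof}

\end{document}
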